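\docum​entclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Quotients of hereditarily scalar-plus-compact spaces]{Quotients of Banach Spaces with the Hereditary Scalar-Plus-Compact Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every separable Banach space not containing $\ell^1$ is a quotient of a Banach
space $X$ such that each operator from a subspace of $X$ into $X$ is a multiple
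of the inclusion plus a compact operator. If the given space is reflexive, $X$
can be taken reflexive. Consequently, every separable reflexive space embeds
into a reflexive space on which every operator is scalar plus compact.
\end{abstract}
\maketitle

\textbf{Introduction.} A Banach space $X$ has the \emph{scalar-plus-compact
property} if every operator on $X$ is of the form $\lambda I+K$ with $K$ compact.
We call $X$ \emph{Hereditarily Scalar-plus-Compact} (H.S.C.) if, for every
subspace $Y$ of $X$, every operator $T:Y\to X$ is the sum of a multiple of the
inclusion and a compact operator. (Spaces are real, operators are bounded and
linear, and subspaces are closed and infinite dimensional.) A projection of
infinite rank and corank is not of this form. Hence an H.S.C. space is
Hereditarily Indecomposable (H.I.).

The converse fails. The first H.I. space, that of W.~Gowers and B.~Maurey
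(\cite{GM}), is not H.S.C. (\cite{G}), and non-trivial operators are known to
exist on subspaces of large classes of H.I. spaces (\cite{S}, \cite{AOST}).
Th.~Schlumprecht asked in \cite{S} whether they exist on some subspace of every
Banach space; see also \cite{AS}. S.~Argyros and R.~Haydon (\cite{AH})
constructed an $\mathcal{L}_\infty$ space with the scalar-plus-compact property
and asked for a reflexive example. Every separable uniformly convex space embeds
into an $\mathcal{L}_\infty$ space with that property (\cite{AFH}). In the
hereditary direction, S.~Argyros and P.~Motakis obtained reflexive H.I. spaces on
whose subspaces the product of any three (\cite{AM1}), and later of any two
(\cite{AM2}), strictly singular operators is compact.

A second line of work shows that H.I. spaces are tied to all other spaces through
their quotients. S.~Argyros and V.~Felouzis (\cite{AF}) proved that a space not
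containing $\ell^1$ has a subspace which is a quotient of an H.I. space, and they
asked whether, in the separable case, the whole space is such a quotient. This
was confirmed by S.~Argyros and A.~Tolias (\cite{AT}). The reflexive counterpart
is due to S.~Argyros and Th.~Raikoftsalis (\cite{AR}).

Here we show that the much stronger H.S.C. property puts no further restriction
on the separable quotients of a space.

\begin{theorem}\label{A}
A separable Banach space $Z$ is a quotient of an H.S.C. space if and only if it
does not contain $\ell^1$. In that case the H.S.C. space can be chosen with a
Schauder basis, and with separable dual if $Z^*$ is separable.
\end{theorem}

The same is true within the class of reflexive spaces.

\begin{theorem}\label{B}
Every separable reflexive Banach space is a quotient of a reflexive H.S.C. space
with a Schauder basis.
\end{theorem}

Duality then gives an embedding theorem.

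\begin{theorem}\label{C}
Every separable reflexive Banach space is isomorphic to a subspace of a reflexive
space $V$ with a Schauder basis such that $V$ and all its quotients have the
scalar-plus-compact property.
\end{theorem}

These statements contain answers to the questions of \cite{S} and \cite{AH}
mentioned above. Their main point, however, is that the quotient (or the subspace)
is prescribed. For example, Hilbert space, $L^p$ for $1<p<\infty$, and
Tsirelson's space are quotients of reflexive H.S.C. spaces, and $c_0$ and the James
tree space are quotients of H.S.C. spaces.

We now describe the idea of the proof and the organization of the paper. The
criteria of \cite{S} and \cite{AOST} produce a non-trivial operator from two weakly
null sequences whose sums grow at very different rates. On the other hand, a space
which maps onto $Z$ inherits lower estimates from $Z$. We therefore make
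\emph{all} seminormalized weakly null sequences of $X$ grow at one rate, faster
than anything that occurs in $Z$. For a large Schreier family $\mathcal S$,
suitable averages of order $n$ with respect to $\mathcal S$ have norm comparable to
$2^{-n}$, with constants independent of $n$. The norm of $X$ is built from an
$\ell^2$-sum of seminorms $p_j$, and an average of order $2\cdot4^j$, multiplied by
$2^{2\cdot 4^j}$, is seen essentially only by $p_j$. Thus the vectors needed for a
coding argument are obtained from any given sequence in a single step, with no
renormalization of blocks. For this reason the coding can be applied to a sequence
and to its image under an operator at the same time, even if the operator is
strictly singular.

The first section contains three combinatorial lemmas. In the second we attach to
$Z$ a ground space $E$ and a subset $W$ whose image fills a ball of $Z$. The tree
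used in the reflexive case comes from \cite{AF}, and its norm from \cite{AR}. In the
other case the ground space, and the use of Bourgain's index, follow \cite{AT}.

The third section defines $X$. The $\ell^2$-sum over weights and saturation under
constraints go back to E.~Odell and Th.~Schlumprecht (\cite{OS}). Coding originates
in \cite{MR}. Coding by vectors, and imposing conditionality through a constraint,
are ideas from \cite{AM2}. Obtaining lower estimates by merging functionals of equal
weight, and requiring weights to be incomparable in a well-founded tree, are ideas
from \cite{AM3} and \cite{AGM}.

The fourth and fifth sections contain the upper and the lower estimates. The
theorems are proved in the sixth section, which ends with some problems.

\section{\textbf{SCHREIER FAMILIES-AVERAGES.}}

In this section we choose a Schreier family adapted to a given space and construct
averages for its iterates. We also prove a lemma on incomparable sets.

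\textbf{Notation.} Vectors and functionals in $c_{00}$ are written in the unit
vector basis $(e_i)$. For $A\subset\N$, $P_A$ is the restriction to $A$, and
$P_{>k}=P_{(k,\infty)}$. The smallest interval containing $\supp x$ is $\ran x$. We
write $A<B$ if $\max A<\min B$, and we say that $A$ is \textbf{beyond} $k$ if
$k<\min A$. A \textbf{block sequence} is a sequence supported in successive finite
intervals. A \textbf{probability} is a vector $c\in c_{00}$ with $c\ge0$ and
$\sum c_m=1$. Inequalities between scalar sequences are coordinatewise.

For families $\mathcal F,\mathcal G$ of finite sets, $\mathcal F[\mathcal G]$
consists of $\emptyset$ and of all unions $F_1\cup\dots\cup F_d$ with
$F_1<\dots<F_d$ in $\mathcal G$ and $\{\min F_i\}_{i\le d}\in\mathcal F$. This
operation is associative. It preserves the properties of being \textbf{hereditary}
(closed under subsets) and \textbf{spreading} (closed under moving elements to the
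right). We denote by $S_\xi$, $\xi<\omega_1$, the Schreier families of \cite{AA}.
Thus $S_0$ consists of the sets with at most one element,
$S_1=\{F:|F|\le\min F\}$ and $S_{\xi+1}=S_1[S_\xi]$. They are hereditary and
spreading, and the restriction of $S_\xi$ to any infinite set is a tree of order at
least $\omega^\xi$.

We use the following known results.

\begin{itemize}
\item[(K1)] (\cite{B}) Let $E$ be separable and not contain $\ell^1$, and let
$c>0$. The tree of finite sequences $(x_i)$ in $B_E$ with
$\|\sum a_ix_i\|\ge c\sum|a_i|$ for all scalars is well founded, of countable order.
\item[(K2)] (\cite{AMT}) Every normalized weakly null sequence has a subsequence
$(x_m)$ such that for each $\delta>0$ there is $c>0$ with the following property. If
$\sum|a_m|=1$ and $\|\sum a_mx_m\|>\delta$, then $\|\sum\pm a_mx_m\|>c$ for all signs.
\item[(K3)] (\cite{Ga}) If $\mathcal F,\mathcal G$ are hereditary families of finite
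sets, every infinite set has an infinite subset $L$ such that either all members of
$\mathcal F$ contained in $L$ belong to $\mathcal G$, or all members of $\mathcal G$
contained in $L$ belong to $\mathcal F$.
\item[(K4)] (\cite{AMT}, \cite{AG}) For $\zeta<\omega_1$, $\eps>0$ and an infinite set
$L$, there is a probability, supported on a subset of $L$ belonging to
$S_{\zeta+1}$, which gives mass less than $\eps$ to every member of $S_\zeta$.
\end{itemize}

\begin{lemma}\label{index}
Let $E$ be a separable Banach space not containing $\ell^1$. There is
$\zeta<\omega_1$ with the following property. For every weakly null sequence $(x_m)$
in $B_E$, every $\delta>0$ and all positive integers $q_1<q_2<\cdots$, there is an
infinite set $L$ such that
\[
\{q_m: m\in L,\ |g(x_m)|>\delta\}\in S_\zeta\qquad\text{for all }g\in B_{E^*}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ exceed the orders of all the trees in (K1). If $\liminf\|x_m\|=0$ the
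conclusion is trivial. Otherwise we may assume that $(x_m)$ is normalized and has
the property in (K2). Let $\mathcal F$ consist of the finite sets $\{q_m:m\in F\}$
for which some $g\in B_{E^*}$ has $|g(x_m)|>\delta$ for all $m\in F$. For such $F$,
(K2) shows that $(x_m)_{m\in F}$ belongs to the tree of (K1), with a constant $c$
independent of $F$. So $\mathcal F$ cannot contain the restriction of $S_\zeta$ to an
infinite subset of $\{q_m\}$. Now apply (K3), noting that the sets in the statement
are finite because $(x_m)$ is weakly null.
\end{proof}

For a fixed $\zeta$ we put
\[
\mathcal S=S_{\zeta+1},\qquad \M_0=S_0,\qquad \M_{l+1}=\mathcal S[\M_l].
\]
These families are hereditary and spreading, they increase with $l$, and
$\M_{a+b}=\M_a[\M_b]$. Also $S_1\cup S_\zeta\subset\mathcal S=\M_1$.

\begin{lemma}\label{averages}
Let $n\ge1$, $\eps>0$, and let $J_1<J_2<\cdots$ be intervals. There is a probability
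$c$ such that $\{\min J_m:c_m>0\}\in\M_n$ and
\[
\sum\{c_m:J_m\cap B\ne\emptyset\}<\eps\qquad\text{for every }B\in S_\zeta[\M_{n-1}].
\]
In particular this holds for every $B\in\M_{n-1}$, and $c_m<\eps$ for all $m$.
\end{lemma}

\begin{proof}
Let $n=1$. If $B\in S_\zeta$, then the set $\{\min J_m:J_m\cap B\neq\emptyset\}$, with
its first element removed, is obtained by moving a subset of $B$ to the right. So it
is a union of two members of $S_\zeta$, and (K4) applies with $\eps/2$.

Let $n\ge2$. Choose inductively consecutive intervals $K_1<K_2<\cdots$, covering
$\N$, and probabilities $c^1,c^2,\dots$, such that $J_m\subset K_i$ whenever
$c^i_m>0$, and $c^i$ satisfies the lemma for $n-1$ and $\eps/(2\min K_i)$. This is
possible since $\min K_i$ is known before $c^i$ is chosen. Let $b$ be given by the
case $n=1$ for the intervals $K_i$ and $\eps/2$. Put $c=\sum b_ic^i$. The condition
on the support follows by spreading.

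Let $B=\bigcup B_t$, where the $B_t\in\M_{n-1}$ are successive and
$\{\min B_t\}\in S_\zeta$. The $i$ for which $K_i$ contains some $\min B_t$ have total
$b$-mass less than $\eps/2$. For any other $i$, the set $B\cap K_i$ is empty or lies
in a single $B_t$ with $\min B_t<\min K_i$. Since $\M_{n-1}=S_1[S_\zeta[\M_{n-2}]]$,
this $B_t$ is a union of fewer than $\min K_i$ members of $S_\zeta[\M_{n-2}]$. Hence
$\sum\{c^i_m:J_m\cap B\neq\emptyset\}<\eps/2$, and the result follows.
\end{proof}

A \textbf{forest order} on $\N$ is a partial order $\preceq$ such that $i\preceq j$
implies $i\le j$, and the predecessors of each element form a chain. The next lemma
is a variant of the incomparability results in Section~3 of \cite{AF}.

\begin{lemma}\label{incomp}
Let $\preceq$ be a forest order, and let $D_1<D_2<\cdots$ be finite sets such that
every chain meets only finitely many of them. Let $\mu_m$ be positive measures on
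$D_m$ with uniformly bounded masses, and let $\eps>0$. Then there are an infinite set
$L$ and sets $D'_m\subset D_m$, $m\in L$, such that $\mu_m(D_m\setminus D'_m)\le\eps$,
and elements of different sets $D_m'$ are incomparable.
\end{lemma}

\begin{proof}
The chains form a compact subset $K$ of $2^{\N}$. Identify $j$ with the chain
$\{i:i\preceq j\}$. Passing to a subsequence, we may assume that $\mu_m$ converges
weak$^*$ to a measure $\mu$ on $K$. The set $U_m$ of chains meeting $D_m$ is clopen.
Each point of $K$ lies in only finitely many $U_m$, so $\mu(U_m)\to0$. We can
therefore choose $m_1<m_2<\cdots$ such that $\mu_{m_j}(U_{m_i})<2^{-i}\eps$ whenever
$i<j$. Put $D'_{m_j}=D_{m_j}\setminus\bigcup_{i<j}U_{m_i}$.
\end{proof}

\section{\textbf{GROUND SPACES.}}

The space $Z$ enters the construction only through a ground space $E$ and a set
$W\subset B_E$ which has to remain bounded in the final norm. In this section we
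isolate the properties of $E$ and $W$ that we need, and we verify them in two cases.

Let $E$ be the completion of $c_{00}$ under a norm with $\|e_i\|_E=1$, and let
$W\subset B_E\cap c_{00}$. A finite family $(g_t)$ of disjointly supported
functionals in $B_{E^*}\cap c_{00}$ is called \textbf{$W$-small} if
\[
\sum_t|g_t(w)|\le\|w\|_E^{1/2}\qquad\text{for all }w\in W.
\]
A family with one member is always $W$-small.

\begin{definition}
Let $E$ and $W$ be as above, and let $\A$ be a family of subsets of $\N$ which
contains all intervals. We call $(E,\A,W)$ a \textbf{ground triple} if the following
hold.
\begin{itemize}
\item[(G1)] $E$ does not contain $\ell^1$.
\item[(G2)] For $A\in\A$, $P_A$ is a contraction on $E$ and $P_AW\subset W$.
\item[(G3)] Let $J_1<J_2<\cdots$ be finite intervals. For each $m$ let $(g_{m,t})_t$ be
a $W$-small family supported in $J_m$, with sum $g_m$, and let $y_m\in c_{00}$. Suppose
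that
\[
\inf_m g_m(y_m)>0,\qquad\sup_m\sup_{A\in\A}|g_m(P_Ay_m)|<\infty .
\]
Then there are an infinite set $L$ and sets $A_m\in\A$ such that
$\inf_{m\in L}g_m(P_{A_m}y_m)>0$ and, for every finite $F\subset L$, the family
$(\frac14P_{A_m}g_{m,t})_{m\in F,\,t}$ is $W$-small.
\end{itemize}
\end{definition}

By (G2), the basis of $E$ is bimonotone, and $(P_Ag_t)$ is $W$-small whenever $(g_t)$
is $W$-small and $A\in\A$.

Both of our examples have the following form. We are given unit vectors $u_i$ in a
space $Z$ and a forest order $\preceq$. We let $\A$ be the family of all $A\subset\N$
such that $i\preceq j\preceq k$ and $i,k\in A$ imply $j\in A$. It contains the
intervals, is closed under intersections, and is compact in $2^\N$. We set
\begin{equation}\label{ground}
Qx=\sum_ix(i)u_i,\qquad\|x\|_E=\sup_{A\in\A}\|QP_Ax\|_Z .
\end{equation}
Then $Q$ and all $P_A$, $A\in\A$, are contractions on $E$. The formula
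$x\mapsto z^*(QP_Ax)$ embeds $E$ isometrically into the space of continuous functions
on $(B_{Z^*},w^*)\times\A$. By dominated convergence,
\begin{equation}\label{wnull}
\begin{gathered}
\text{a bounded sequence $(x_m)$ in $E$ is weakly null}\\
\text{if $(QP_Ax_m)$ is weakly null for every $A\in\A$.}
\end{gathered}
\end{equation}

\begin{proposition}\label{groundI}
Let $Z\neq\{0\}$ be separable and not contain $\ell^1$. There are a ground triple
$(E,\A,W)$ and an operator $Q:E\to Z$ such that $Q(W)$ is dense in
$S_Z\cup\{0\}$. Moreover, a bounded block sequence $(x_m)$ is weakly null in $E$
whenever $(Qx_m)$ is weakly null.
\end{proposition}

\begin{proof}
Take $(u_i)$ dense in the unit sphere $S_Z$, and let $\preceq$ be the usual order, so
that $\A$ is the family of intervals. Define $E$ and $Q$ by (\ref{ground}), and let
$W=\{e_i:i\in\N\}\cup\{0\}$. Then (G2) is clear. So is (G3), since every disjointly
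supported family in $B_{E^*}\cap c_{00}$ is $W$-small.

For a block sequence and an interval $A$, the vector $P_Ax_m$ is eventually $x_m$ or
eventually $0$. So the last assertion follows from (\ref{wnull}). If $E$ contained
$\ell^1$, some block sequence $(x_m)$ would be equivalent to its basis. By Rosenthal's
theorem (\cite{R}) we could assume that $(Qx_m)$ is weakly Cauchy. Then
$(x_{2m}-x_{2m-1})$ would be weakly null, which is absurd.
\end{proof}

\begin{proposition}\label{groundII}
Let $Z$ be reflexive with a normalized bimonotone basis $(z_n)$. There are a ground
triple $(E,\A,W)$, with $(e_i)$ shrinking in $E$, and an operator $Q:E\to Z$ such that
$\frac12B_Z\subset Q(W)+\frac14B_Z$.
\end{proposition}

\begin{proof}
Consider the non-empty finite sequences $\delta=(a_1,\dots,a_n)$ with
$a_i\in2^{-i-2}\mathbb Z$ and $\|\sum a_iz_i\|\le1$, ordered by extension. There are
finitely many of each length. We identify them with $\N$, listing them by increasing
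length, and obtain a forest order. For $\delta$ as above put $a_\delta=a_n$ and
$u_\delta=z_n$. Define $E$ and $Q$ by (\ref{ground}).

A \emph{segment} is a finite chain belonging to $\A$. Let $W$ consist of the vectors
\[
w_\sigma=\sum_{\delta\in\sigma}a_\delta e_\delta,\qquad\sigma\text{ a segment}.
\]
We have $P_Aw_\sigma=w_{\sigma\cap A}$, and $\|w_\sigma\|_E=\|Qw_\sigma\|\le1$ by
bimonotonicity. This gives (G2). If $\|z\|\le1/2$, we truncate the expansion of $z$
with an error of at most $1/8$, and round its coefficients with a total error of at
most $1/8$. This gives $w\in W$ with $\|z-Qw\|\le1/4$.

If $(x_m)$ is a bounded block sequence and $A\in\A$, then $(QP_Ax_m)$ is bounded and
coordinatewise null in $Z$, hence weakly null. By (\ref{wnull}), $(e_i)$ is shrinking.
In particular (G1) holds.

We prove (G3). Let $c=\inf g_m(y_m)$. For $\delta\in J_m$ let $\rho(\delta)$ be the norm
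of $w_\sigma$, where $\sigma=\{\delta'\in J_m:\delta'\preceq\delta\}$. The function
$\rho$ is non-decreasing along chains in $J_m$. So for $\eps>0$ the sets
\[
A_m^\eps=\{\delta\in J_m:\rho(\delta)\le\eps\},\qquad B_m^\eps=J_m\setminus A_m^\eps
\]
belong to $\A$. Also $\|P_{A_m^\eps}w\|_E\le\eps$ for all $w\in W$.

\textbf{Case 1:} \emph{for each $\eps>0$, $g_m(P_{A_m^\eps}y_m)\ge c/2$ for infinitely
many $m$.} Choose $\eps_1=1,m_1,\eps_2,m_2,\dots$ in turn, with $(m_i)$ increasing, so
that this inequality holds for $(\eps_i,m_i)$ and
\[
\sqrt{\eps_{i+1}}\le\min\{\sqrt{\eps_i}/2,\ 2^{-i}/d_i\},
\]
where $d_i$ is the size of the family $(g_{m_i,t})_t$. Put $A_{m_i}=A_{m_i}^{\eps_i}$.
If $w\in W$ and $r=\|w\|_E>0$, then
\[
\sum_t|g_{m_i,t}(P_{A_{m_i}}w)|\le\min\{d_ir,\ \sqrt r,\ \sqrt{\eps_i}\}.
\]
Let $i_0$ be the last $i$ with $\eps_i\ge r$. For $i<i_0$ we have
$d_ir\le d_i\sqrt{\eps_{i+1}}\sqrt r\le2^{-i}\sqrt r$, while
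$\sum_{i>i_0}\sqrt{\eps_i}\le2\sqrt r$. So the sum over all $i$ is at most $4\sqrt r$, as
required.

\textbf{Case 2:} \emph{for some $\eps>0$, $g_m(P_{B_m^\eps}y_m)\ge c/2$ for all large
$m$.} Let $D_m$ be the set of $\preceq$-minimal elements of $B_m^\eps$. The set
$B_m^\eps$ is the disjoint union of the cones
$C_\delta=\{\delta'\in J_m:\delta\preceq\delta'\}$, $\delta\in D_m$, and any union of
these cones belongs to $\A$. Separating positive and negative terms, we see that the
measures $\mu_m(\{\delta\})=|g_m(P_{C_\delta}y_m)|$ have uniformly bounded masses.

An infinite branch corresponds to a series $\sum a_nz_n$ with bounded partial sums,
which converges because $Z$ is reflexive. If the branch meets $D_m$, it has a segment
$\sigma\subset J_m$ with $\|Qw_\sigma\|>\eps$. So every chain meets only finitely many
$D_m$. Apply Lemma \ref{incomp} with error $c/4$, and put
$A_m=\bigcup_{\delta\in D'_m}C_\delta$ for $m\in L$. Then $g_m(P_{A_m}y_m)\ge c/4$. A
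segment meets at most one of the sets $A_m$, so the required families are $W$-small.
\end{proof}

\section{\textbf{CONSTRUCTION OF THE SPACE $X$.}}

In this and the next two sections we fix a ground triple $(E,\A,W)$ and an ordinal
$\zeta$ given by Lemma \ref{index} for $E$. Here we define a space $X$ with
$W\subset B_X\subset B_E$.

\textbf{Notation.} For $k\ge1$ we put
\[
\Lambda_k=\{l\in\N:4^k\le l<4^{k+1}\},\qquad n_k=2\cdot4^k,\qquad\theta_k=2^{-4^k}.
\]
Thus $2^{-l}\le\theta_k$ for $l\in\Lambda_k$, and $\sum\theta_k\le1/8$.

\textbf{The coding.} Consider the finite sequences
$(r,(\xi_1,i_1),\dots,(\xi_d,i_d))$, where $r,i_1,\dots,i_d\in\N$, $0\le d<r$, and
$\xi_1,\dots,\xi_d\in c_{00}$ have rational coordinates. Order them by extension. If
$d\geq1$ we call $\xi_d$ the \textbf{label} of the sequence. We identify these
sequences with $\N$, listing each one after its initial segments. This gives a forest
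order, and from now on $\preceq$ denotes this order. All its chains are finite. For
each $N$ there are arbitrarily large elements from which we can make $N$ successive
steps upwards. At each step we may prescribe the label and still have infinitely many
immediate successors to choose from. If $k\prec k'$, we write $\xi(k,k')$ for the
label of the immediate successor of $k$ which is $\preceq k'$.

\begin{definition}\label{sums}
Let $(G_k)$ be a sequence of subsets of $c_{00}$ and let $l\ge0$. An
\textbf{$l$-sum} is a functional $\phi=\phi_1+\dots+\phi_d$, given together with
finite intervals $I_1<\dots<I_d$ such that $\{\min I_t\}_{t\le d}\in\M_l$ and
$\supp\phi_t\subset I_t$, which is of one of the following two types.

\textbf{Type I.} The \textbf{terms} $\phi_t$ form a $W$-small family.

\textbf{Type II.} The terms are $\phi_t=\sum_{k\in I_t}v(k)f_k$, where $v\ge0$ is
supported in $\bigcup I_t$, $\|P_{I_t}v\|_2\le1$, and $f_k\in G_k$ is supported in
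$I_t$ for $k\in I_t$. Moreover,
\begin{equation}\label{constraint}
|f_k(\xi(k,k'))|\le1/k
\end{equation}
whenever $1<t<t'$, $k\in I_t$, $k'\in I_{t'}$, $v(k)v(k')\ne0$ and $k\prec k'$.

A sum of type II is \textbf{strict} if (\ref{constraint}) also holds for $t=1$. Every
sum of type I is called strict. A sum is \textbf{beyond} $k$ if $I_1$ is beyond $k$.
\end{definition}

\begin{definition}
Put $G_k^0=\{0\}$. Let $G_k^{s+1}$ be the convex hull of $0$ and of the functionals
$2^{-l}\phi$, where $l\in\Lambda_k$ and $\phi$ is an $l$-sum beyond $k$ with respect
to the sets $(G^s_{k'})_{k'}$. These sets increase with $s$. Put $G_k=\bigcup_sG_k^s$.
From now on, sums are taken with respect to $(G_k)$. For $x\in c_{00}$ we define
\[
p_k(x)=\sup_{f\in G_k}|f(x)|,\qquad p(x)=(p_k(x))_{k\in\N},\qquad
\|x\|=\max\{\|x\|_E,\ \|p(x)\|_2\}.
\]
The space $X$ is the completion of $c_{00}$ under this norm.
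\end{definition}

Each sum involves only finitely many functionals $f_k$. Hence $p_k(x)$ is the
supremum of $2^{-l}|\phi(x)|$ over all $l\in\Lambda_k$ and all $l$-sums $\phi$ beyond
$k$.

If we delete some terms of a sum, what remains is an $l'$-sum for every $l'$ such
that the minima of the remaining intervals form a member of $\M_{l'}$. It is strict
if the first term was deleted. In a sum of type I we may apply $P_A$, $A\in\A$, to
all terms. In a sum of type II we may replace any $v(k)$ by $0$, and any $f_k$ by
$-f_k$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] Each $G_k$ is convex and symmetric, its members are supported beyond $k$,
and $P_IG_k\subset G_k$ for every interval $I$.
\item[(b)] The norm is finite on $c_{00}$, and $(e_i)$ is a bimonotone basis of $X$.
\item[(c)] Every term of a sum has norm at most $1$ in $X^*$. If $l<4^{k+1}$, every
$l$-sum beyond $k$ has norm at most $2^{\max(l,4)}$ in $X^*$.
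\item[(d)] $W\subset B_X$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We argue by induction on $s$. Only the invariance under $P_I$ needs comment. For
type I it follows from (G2). For type II, keep the terms whose intervals meet $I$,
and replace each $f_k$ by $P_If_k$. Only the first and the last of the remaining
terms change, and (\ref{constraint}) puts no condition on the functionals in these two
terms.

(b) Let $x$ be supported in $[1,N]$. Then $p_k(x)=0$ for $k\ge N$. At most $N$ terms
of a sum act on $x$, so $p_k(x)\le N\max\{\|x\|_E,\|P_{>k}p(x)\|_2\}$. Finiteness
follows by downward induction on $k$. Bimonotonicity follows from (a) and (G2).

(c) The first assertion is clear for type I, and follows from the Cauchy--Schwarz
inequality for type II. For the second, note that the sum is also a
$\max(l,4)$-sum, and that $\max(l,4)\in\Lambda_{k'}$ for some $k'\le k$.

(d) We show by induction on $s$ that $|f(w)|\le\theta_k$ for $f\in G^s_k$ and
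$w\in W$. It suffices to see that $|\phi(w)|\le1$ for each sum $\phi$ used at the
next stage. For type I this holds because the family is $W$-small. For type II we
have $|\phi(w)|\le\sum_{k'}v(k')\theta_{k'}\le1$. Hence $\|p(w)\|_2\le1$.
\end{proof}

The identity on $c_{00}$ extends to a contraction from $X$ into $E$. Through it we
regard $X$ as a linear subspace of $E$.

\section{\textbf{UPPER ESTIMATES.}}

We show that an average of order $n_j$, multiplied by $2^{n_j}$, has bounded norm,
and that its sequence of seminorms is concentrated at the coordinate $j$, up to a
fixed element of $\ell^2$. The constraint (\ref{constraint}) plays no role in this
section.

\begin{definition}
A block sequence $(x_m)$ in $B_X$ is \textbf{prepared}, with intervals
$J_1<J_2<\cdots$, if $\supp x_m\subset J_m$, the sequence $p(x_m)$ converges
coordinatewise to some $\bar p$, and
\begin{equation}\label{prepared}
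p(x_m)\le\bar p+h_m+r_m,\qquad\text{where }h_m=P_{J_m}p(x_m),\ r_m\ge0,\ \|r_m\|_2\to0 .
\end{equation}
\end{definition}

Note that $\|\bar p\|_2\le1$, and that subsequences of prepared sequences are
prepared. Suppose that $x_m\in B_X$ is supported in $K_m$, where $K_1<K_2<\cdots$ are
finite intervals. Then some subsequence is prepared, with intervals $J_m\supset K_m$.
Indeed, pass to a subsequence for which $p(x_m)\to\bar p$ coordinatewise and
$\|P_{[1,\max K_{m-1}]}(p(x_m)-\bar p)\|_2\le 1/m$. Put $J_1=K_1$ and
$J_m=(\max K_{m-1},\max K_m]$ for $m\geq2$, and recall that $p(x_m)$ vanishes beyond
$\max K_m$.

\begin{proposition}\label{upper}
Let $(x_m)$ be a prepared sequence, with intervals $J_m$, which is weakly null in $E$.
There is $\beta\in\ell^2$, $\beta\ge0$, with the following property. For all
$j,M_0\in\N$ and $0<\eta\le1$ there are $M\ge\max(j,M_0)$ and a probability $c$ such
that, with
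\[
n=n_j,\qquad x=2^n\sum_mc_mx_m,
\]
we have:
\begin{itemize}
\item[(a)] the set $\{\min J_m:c_m>0\}$ is beyond $M$ and belongs to $\M_n$, and
$2^nc_m\le1$ for all $m$;
\item[(b)] $|\phi(x)|\le\eta$ for every $l$-sum $\phi$ beyond $M$ with $l\le n-2$, and
in particular $\|x\|_E\le\eta$;
\item[(c)] $\|x\|\le50$, and $p(x)\le35e_j+\beta+r$ for some $r\geq0$ with
$\|r\|_2\le\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
With $\bar p(0)=0$, define
\[
\beta(k)=51\theta_k+\sqrt{\theta_k}+2\bar p(k-1)+2\bar p(k).
\]
Given $j,M_0,\eta$, put $\delta=2^{-2n-3}\eta$. Choose $M\ge\max(j,M_0,\delta^{-2})$ with
$\|P_{>M}\bar p\|_2\le\delta$. Using Lemma \ref{index}, pass to a subsequence such
that every $J_m$ is beyond $M$, $\|r_m\|_2\le\delta$, and
\begin{equation}\label{Ebound}
\{\min J_m:|g(x_m)|>\delta\}\in S_\zeta\qquad\text{for all }g\in B_{E^*}.
\end{equation}
Let $c$ be given by Lemma \ref{averages} for $n$ and $\eps=\delta^2/M$. Then (a) holds,
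and $\|c\|_2\le\sqrt\eps\le\delta$.

\textbf{Proof of (b).} Let $\phi$ be an $l$-sum beyond $M$, with $l\le n-2$. We first
note that for each term $\phi_t$,
\[
H_t=\{\min J_m:|\phi_t(x_m)|>3\delta\}\in\mathcal S .
\]
For type I this follows from (\ref{Ebound}). For type II, put $v_t=P_{I_t}v$. By
(\ref{prepared}),
\[
|\phi_t(x_m)|\le\langle v_t,p(x_m)\rangle\le2\delta+\langle v_t,h_m\rangle .
\]
The $h_m$ are disjointly supported and of norm at most $1$, so
$\sum_m\langle v_t,h_m\rangle^2\le1$. Thus $H_t$ has at most $\delta^{-2}\le M$
elements, all beyond $M$, and so $H_t\in S_1$.

Put $B=\{\min I_t\}\in\M_l$ and $B'=\bigcup_t(H_t\cap I_t)$. Then
$B'\in\M_l[\mathcal S]=\M_{l+1}$, so both $B$ and $B'$ belong to $\M_{n-1}$. If $J_m$
misses $B$, the only term that can act on $x_m$ is one with $\min J_m\in I_t$. If
$J_m$ also misses $B'$, it follows that $|\phi(x_m)|\le3\delta$. The remaining $m$
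have total mass less than $2\eps$, and for them $|\phi(x_m)|\le2^n$ by Lemma
\ref{basic}(c). Therefore
\[
|\phi(x)|\le2^n(3\delta+2^{n+1}\eps)\le\eta .
\]
Every $g\in B_{E^*}$ supported in a finite interval beyond $M$ is a $0$-sum beyond $M$.
Hence $\|x\|_E\le\eta$.

\textbf{Proof of (c).} For the coordinates beyond $M$, (\ref{prepared}) and the triangle
inequality give
\begin{equation}\label{late}
\|P_{>M}p(x)\|_2\le2^n(\delta+\|c\|_2+\delta)\le3\cdot2^n\delta .
\end{equation}
Now let $k\le M$ and $l\in\Lambda_k$, and let $\phi$ be an $l$-sum beyond $k$.

\textbf{Case 1:} $l\le n-2$. This is always the case if $k<j$. Since $x$ is supported
beyond $M$, at most one term with $\min I_t\le M$ acts on $x$. By (b),
\begin{equation}\label{low}
2^{-l}|\phi(x)|\le\theta_k(\|x\|+1).
\end{equation}

\textbf{Case 2:} $l\ge n-1$, so that $k\ge j$. Put $l'=l-n+1$. Since
$\M_l=\M_{n-1}[\M_{l'}]$, the set $\{\min I_t\}$ is a union of successive sets
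$F_i\in\M_{l'}$ with $B=\{\min F_i\}\in\M_{n-1}$. The $m$ for which $J_m$ meets $B$
have total mass less than $\eps$, and for them $|\phi(x_m)|\le2^l$. If $J_m$ misses
$B$, all the numbers $\min I_t$ lying in $J_m$ belong to one $F_i$. The corresponding
terms therefore form an $l'$-sum $\phi^m$ beyond $M$, and at most one other term acts
on $x_m$. Hence
\[
2^{-l}|\phi(x)|\le2^n\eps+2^{n-l}+2\sum_{J_m\cap B=\emptyset}c_m2^{-l'}|\phi^m(x_m)| .
\]
If $k=j$, then $2^{-l'}|\phi^m(x_m)|\le16$ by Lemma \ref{basic}(c), and so
\begin{equation}\label{middle}
2^{-l}|\phi(x)|\le1+2+32=35 .
\end{equation}
If $k>j$, then $l\ge4^k\ge2n$. Thus $2^{n-l}\le\sqrt{\theta_k}$. Also $l/2\le l'\le l$,
so $l'\in\Lambda_{k-1}\cup\Lambda_k$, and
$2^{-l'}|\phi^m(x_m)|\le p_{k-1}(x_m)+p_k(x_m)$. Put $\rho=\sum c_mr_m$. The $h_m$
vanish on $[1,M]$, so (\ref{prepared}) gives
\begin{equation}\label{high}
2^{-l}|\phi(x)|\le2^n\eps+\sqrt{\theta_k}+2(\bar p+\rho)(k-1)+2(\bar p+\rho)(k).
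\end{equation}

Combining (\ref{late})--(\ref{high}), we obtain for every $k$
\[
p_k(x)\le35e_j(k)+\theta_k(\|x\|+1)+\sqrt{\theta_k}+2\bar p(k-1)+2\bar p(k)+r(k),
\]
where $r\ge0$ and $\|r\|_2\le3\cdot2^n\delta+2^n\eps\sqrt M+4\delta\le\eta$. Taking
$\ell^2$-norms and using $\|x\|_E\le1$, we get $\|x\|\le41+\|x\|/8$. So $\|x\|\le50$,
and (c) follows.
\end{proof}

\begin{corollary}\label{noell1}
A bounded sequence in $X$ which is weakly null in $E$ is weakly null in $X$. The space
$X$ does not contain $\ell^1$. If $(e_i)$ is shrinking in $E$, it is shrinking in $X$.
\end{corollary}

\begin{proof}
Such a sequence is coordinatewise null. So, up to scaling, each of its subsequences
has a further subsequence which is a norm null perturbation of a prepared sequence. By
Proposition \ref{upper}, every prepared sequence that is weakly null in $E$ has
convex combinations, arbitrarily far out, of arbitrarily small norm. This proves the
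first assertion, and the third follows from it. By (G1) and Rosenthal's theorem,
every bounded sequence in $X$ has a subsequence which is weakly Cauchy in $E$. Its
consecutive differences are then weakly null in $X$. So $X$ does not contain $\ell^1$.
\end{proof}

\section{\textbf{LOWER ESTIMATES-DEPENDENT SEQUENCES.}}

We first show that every seminormalized block sequence is normed, along a
subsequence, by sums that can be merged with each other. We then use the coding to
prove that a weakly null block sequence cannot dominate a sequence which stays away
from its multiples.

\begin{definition}
A sequence $(\phi_m)$ of $l$-sums of the same type is \textbf{compatible} if the
intervals of $\phi_m$ precede those of $\phi_{m+1}$, and the terms of any finitely many
of the $\phi_m$, listed in order, form a $W$-small family (for type I) or satisfy
(\ref{constraint}) (for type II).
\end{definition}

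Suppose that $(\phi_m)$ is compatible and that the intervals of $\phi_m$ lie in $J_m$,
where $J_1<J_2<\cdots$. Since $\M_n$ is spreading and $\M_n[\M_l]=\M_{n+l}$,
\begin{equation}\label{merge}
\sum_{m\in F}\phi_m\ \text{ is an $(n+l)$-sum whenever }\{\min J_m:m\in F\}\in\M_n .
\end{equation}

\begin{lemma}\label{lower}
Let $(y_m)$ be a bounded block sequence in $X$ with $\liminf\|y_m\|>0$. After passing
to a subsequence, there are $l\ge0$ and a compatible sequence of $l$-sums $(\phi_m)$
such that $\supp\phi_m\subset\ran y_m$ and $\phi_m(y_m)$ converges to a positive limit.
\end{lemma}

\begin{proof}
We may assume that $(y_m)$ is prepared, with $J_m$, $\bar p$ and $h_m$ as in
(\ref{prepared}). We first find, along a subsequence, strict $l$-sums $\phi_m$ of one
type, with intervals inside $J_m$, such that $c=\inf\phi_m(y_m)>0$. Their terms, and
the functionals $f_k$ occurring in them, will be supported in $\ran y_m$.

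If $\limsup\|y_m\|_E>0$, take for $\phi_m$ a functional in $B_{E^*}$ which is supported
in $\ran y_m$ and norms $y_m$ in $E$. This is a $0$-sum of type I.

If $\limsup\|h_m\|_2>0$, take $v=h_m/\|h_m\|_2$. For $k\in J_m$ choose $f_k\in G_k$,
supported in $\ran y_m$, with $f_k(y_m)\ge p_k(y_m)/2$. Then $\phi_m=\sum v(k)f_k$ is a
$0$-sum of type II with the single interval $J_m$, and $\phi_m(y_m)\ge\|h_m\|_2/2$.

In the remaining case $s=\limsup\|y_m\|$ satisfies $0<s\le\|\bar p\|_2$. Since
$\sum\theta_k<1$, there is $k$ with $\bar p(k)>\theta_ks$. So there is $c'>0$ such that,
for all large $m$, there are $l\in\Lambda_k$ and an $l$-sum $\phi$ with
\[
2^{-l}\phi(y_m)\ge\theta_k\|y_m\|+c' .
\]
Delete the first term whose interval meets $\ran y_m$, together with all earlier
terms, and cut the rest of the sum at $\max\supp y_m$. What remains is a strict
$l$-sum $\phi_m$ with intervals inside $\ran y_m$, and $\phi_m(y_m)\ge c'$. Along a
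subsequence, $l$ and the type are constant.

It remains to make the sums compatible. By Lemma \ref{basic}(c), all $l$-sums that
start far enough out have norm at most $2^{l+4}$.

Suppose the $\phi_m$ are of type I. Then the functionals $P_A\phi_m$, $A\in\A$, are again
$l$-sums, so (G3) applies. We replace $\phi_m$ by $\frac14P_{A_m}\phi_m$ for $m\in L$.

Suppose that $\phi_m=\sum_kv_m(k)f_{m,k}$ is of type II. Let $D_m=\supp v_m$ and
$\mu_m(\{k\})=v_m(k)|f_{m,k}(y_m)|$. Since the signs of the $f_{m,k}$ may be changed,
$\mu_m$ has mass at most $2^{l+4}$. All chains of the coding order are finite. So Lemma
\ref{incomp} applies with error $c/2$, and we replace $v_m$ by $P_{D_m'}v_m$ for
$m\in L$. Now (\ref{constraint}) is void for two terms coming from different $\phi_m$,
and it holds for two terms of the same $\phi_m$ by strictness.

In both cases the numbers $\phi_m(y_m)$ are bounded and stay away from $0$, and we pass
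to a subsequence along which they converge.
\end{proof}

\begin{corollary}\label{bc}
The basis of $X$ is boundedly complete.
\end{corollary}

\begin{proof}
Otherwise there is a block sequence $(y_m)$ with $\inf\|y_m\|>0$ and bounded partial
sums. Let $(\phi_m)$ be given by Lemma \ref{lower}, with limit $\alpha$. For any $d$,
the sum of $d$ of the $\phi_m$, taken far enough out, is an $(l+1)$-sum by
(\ref{merge}). So its norm is at most $2^{l+5}$. Since $\supp\phi_m\subset\ran y_m$, it
takes a value of at least $d\alpha/2$ on a partial sum of $\sum y_m$. This is
impossible for large $d$.
\end{proof}

\begin{proposition}\label{main}
Let $(x_m)$ and $(y_m)$ be bounded sequences in $X$, with $x_m$ and $y_m$ supported in
a finite interval $K_m$, where $K_1<K_2<\cdots$. Suppose that $\|x_m\|\le1$, that
$(x_m)$ is weakly null in $E$, and that
\[
\liminf_m\|y_m-tx_m\|>0\qquad\text{for every }t\in\mathbb R .
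\]
Then there is $\kappa>0$ such that for every $N$ there is $a\in c_{00}$ with
$0\le a_m\le1$ and
\[
\Big\|\sum a_mx_m\Big\|\le60\sqrt N,\qquad\Big\|\sum a_my_m\Big\|\ge\kappa N .
\]
\end{proposition}

\begin{proof}
We pass to subsequences freely.

\textbf{Step 1: separating functionals.} Lemma \ref{lower} gives a compatible sequence
$(\phi_m)$ with $\phi_m(y_m)\to\alpha>0$. We may assume that $\phi_m(x_m)\to\gamma$. If
$\gamma=0$, put $\psi_m=\phi_m/\alpha$. Otherwise apply Lemma \ref{lower} to
$u_m=y_m-(\alpha/\gamma)x_m$. We get a compatible sequence $(\phi'_m)$ with
$\phi'_m(u_m)\to\alpha'>0$ and $\phi'_m(x_m)\to\gamma'$, and we put
\[
\psi_m=\frac1{\alpha'}\Big(\phi'_m-\frac{\gamma'}{\gamma}\phi_m\Big).
\]
Since $\phi_m(u_m)\to0$, in both cases we have
\[
\psi_m(x_m)\to0,\qquad\psi_m(y_m)\to1 .
\]
We may assume that $(x_m)$ is prepared, with intervals $J_m$ which contain $K_m$ and the
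intervals of $\phi_m$ and $\phi'_m$. For a fixed $l$ we have $n_j+l\in\Lambda_j$ for all
large $j$. Therefore, by (\ref{merge}) and Lemma \ref{basic}(a), there are $\Gamma\ge1$ and
$j_0$ such that for $j\ge j_0$,
\begin{equation}\label{inG}
\Gamma^{-1}2^{-n_j}\sum_{m\in F}\psi_m\in G_j
\end{equation}
whenever $\{\min J_m:m\in F\}$ is beyond $j$ and belongs to $\M_{n_j}$. Let $\beta$ be
given by Proposition \ref{upper} for $(x_m)$.

\textbf{Step 2: the dependent sequence.} Fix $N$. Choose $k_1\ge\max(N,j_0,2)$, from
which $N$ steps upwards can be made in the coding order, such that
\begin{equation}\label{tail}
\|P_{[k_1,\infty)}\beta\|_2\le1/N .
\end{equation}
Suppose that $k_i$ has been chosen, where $i\le N$. Apply Proposition \ref{upper} with
$j=k_i$ and $\eta=1/N$. Take $M_0$ so large that $|\psi_m(x_m)|\le1/(2k_i)$ and
$\psi_m(y_m)\ge1/2$ whenever $J_m$ is beyond $M_0$. We obtain $M_i\ge k_i$ and a
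probability $c^i$. With $n=n_{k_i}$, put
\[
x^i=2^n\sum_mc^i_mx_m,\qquad y^i=2^n\sum_mc^i_my_m,\qquad
f^i=\Gamma^{-1}2^{-n}\sum_{c^i_m>0}\psi_m .
\]
By (\ref{inG}), $f^i\in G_{k_i}$. Moreover $|f^i(x^i)|\le1/(2k_i)$ and
$f^i(y^i)\ge1/(2\Gamma)$. Choose $\xi^i\in c_{00}$ with rational coordinates such that
\begin{equation}\label{label}
\|\xi^i-x^i\|\le1/(2k_i).
\end{equation}
Let $k_{i+1}$ be an immediate successor of $k_i$, with label $\xi^i$, which exceeds
$\max J_m$ for all $m$ with $c^i_m>0$.

Put $x=\sum_{i\le N}x^i$ and $y=\sum_{i\le N}y^i$. The probabilities $c^i$ have disjoint
supports. So $x=\sum a_mx_m$ and $y=\sum a_my_m$ with the same coefficients, and
$0\le a_m\le1$.

\textbf{Step 3: the norm of $y$.} We claim that $f=\sum_{i\le N}f^i$ is a $4$-sum of
type II beyond $1$, with intervals $[k_i,k_{i+1})$ and $v=\sum_{i\le N}e_{k_i}$. Indeed,
$\{k_1,\dots,k_N\}\in S_1$. For $i<i'$ we have $\xi(k_i,k_{i'})=\xi^i$, and
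$|f^i(\xi^i)|\le1/k_i$ by (\ref{label}). Hence
\[
\|y\|\ge\frac{f(y)}{16}\ge\frac N{32\Gamma},
\]
and we may take $\kappa=1/(32\Gamma)$.

\textbf{Step 4: the norm of $x$.} By Proposition \ref{upper} and (\ref{tail}),
\begin{equation}\label{big}
\|x\|_E\le1,\qquad\|P_{[k_1,\infty)}p(x)\|_2\le35\sqrt N+2 .
\end{equation}
Let $k<k_1$ and $l\in\Lambda_k$, and let $\phi$ be an $l$-sum. Note that
$l<4^{k_1}\le n_{k_i}-2$ for all $i$. Obtain $\phi'$ from $\phi$ by deleting the first
term and all terms with $\min I_t<k_1$. At most one deleted term acts on $x$, so
\[
|\phi(x)|\le\|x\|+|\phi'(x)| .
\]
The sum $\phi'$ is strict, and its intervals lie in $[k_1,\infty)$.

Fix $i$. By Proposition \ref{upper}(b), the terms of $\phi'$ whose intervals are beyond
$M_i$ contribute at most $1/N$ to $|\phi'(x^i)|$. At most one other term $\phi_t$ acts
on $x^i$. If $\phi$ is of type I, then $|\phi_t(x^i)|\le\|x^i\|_E\le1/N$, and so
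$|\phi'(x)|\le2$.

Suppose that $\phi'=\sum_q v(q)f_q$ is of type II. Apply Proposition \ref{upper}(c) to
the coordinates $q\ne k_i$, and use (\ref{tail}). This gives
\[
|\phi_t(x^i)|\le v(k_i)|f_{k_i}(x^i)|+2/N,
\]
where the first summand is read as $0$ if $v(k_i)=0$. Summing over $i$,
\[
|\phi'(x)|\le3+\sum_{i\le N}v(k_i)|f_{k_i}(x^i)| .
\]
If the last sum is not zero, let $I$ be the last interval of $\phi'$ which contains
some $k_{i'}$ with $v(k_{i'})\ne0$. Suppose that $v(k_i)\ne0$ and that $k_i$ lies in an
earlier interval. Then $k_i\prec k_{i'}$, and (\ref{constraint}) gives
$|f_{k_i}(\xi^i)|\le1/k_i$. By (\ref{label}), $|f_{k_i}(x^i)|\le2/N$. So these $i$
contribute at most $2$. The $i$ with $k_i\in I$ contribute at most
$50\sum_{k_i\in I}v(k_i)\le50\sqrt N$.

Thus $|\phi'(x)|\le55\sqrt N$ for both types. Consequently
\[
p_k(x)\le\theta_k(\|x\|+55\sqrt N)\qquad\text{for }k<k_1 .
\]
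Together with (\ref{big}), this yields
$\|x\|\le37\sqrt N+\frac18(\|x\|+55\sqrt N)$, and so $\|x\|\le60\sqrt N$.
\end{proof}

\section{\textbf{FINAL RESULTS-PROBLEMS.}}

We now determine the operators on the subspaces of $X$ and prove the theorems of the
Introduction.

\begin{theorem}\label{general}
Let $(E,\A,W)$ be a ground triple. The space $X$ is an H.S.C. space with a boundedly
complete basis, and $W\subset B_X\subset B_E$. If the basis of $E$ is shrinking, then
$X$ is reflexive.
\end{theorem}

\begin{proof}
By Lemma \ref{basic}, Corollaries \ref{noell1} and \ref{bc}, and James' criterion for
reflexivity, only the H.S.C. property remains to be proved. Let $Y$ be a subspace of
$X$ and let $T:Y\to X$ be an operator.

\textbf{Claim.} \emph{For every normalized weakly null sequence $(u_m)$ in $Y$ there is
$t\in\mathbb R$ with $\liminf\|Tu_m-tu_m\|=0$.}

Suppose not. Both $(u_m)$ and $(Tu_m)$ are coordinatewise null. After passing to a
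subsequence, we can find $x_m\in B_X$ and $y_m$, supported in the same successive
finite intervals, such that
\[
\sum_m\big(\|u_m-x_m\|+\|Tu_m-y_m\|\big)\le1 .
\]
These sequences satisfy the hypotheses of Proposition \ref{main}. Applying $T$ to
$\sum a_mu_m$, we get
\[
\kappa N-1\le\|T\|(60\sqrt N+1)\qquad\text{for every }N,
\]
which is impossible. This proves the Claim.

Since $X$ does not contain $\ell^1$, Rosenthal's theorem provides a normalized weakly
null sequence $(u_m)$ in $Y$. By the Claim we may assume that $Tu_m-\lambda u_m\to0$ for
some $\lambda$. Suppose that $u\mapsto Tu-\lambda u$ is not compact. By Rosenthal's
theorem again, there is a normalized weakly null sequence $(u'_m)$ in $Y$ with
$\inf\|Tu'_m-\lambda u'_m\|>0$. By the Claim we may assume that
$Tu'_m-\lambda'u'_m\to0$, and then $\lambda'\ne\lambda$. Passing to subsequences, we may
also assume that $u_1,u'_1,u_2,u'_2,\dots$ is a basic sequence. The Claim, applied to the
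normalization of $(u_m+u'_m)$, gives $t$ with
\[
\liminf_m\|(\lambda-t)u_m+(\lambda'-t)u'_m\|=0 .
\]
This forces $\lambda=t=\lambda'$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{A}}]
If $Z$ contains $\ell^1$, so does every space that maps onto $Z$, by the lifting
property of $\ell^1$. Such a space is not H.S.C.

Conversely, suppose that $Z\ne\{0\}$ does not contain $\ell^1$. Let $X$ be the space given
by Theorem \ref{general} for the ground triple of Proposition \ref{groundI}. The operator
$Q$ is bounded on $X$, and $Q(B_X)$ contains a dense subset of $S_Z$. Hence $Q$ maps $X$
onto $Z$.

Suppose in addition that $Z^*$ is separable. It suffices to show that $Q^*(Z^*)$ and the
coordinate functionals span a dense subspace of $X^*$. Let $x^{**}\in X^{**}$ annihilate
all of these. Since $X$ is separable and does not contain $\ell^1$, $x^{**}$ is the
weak$^*$ limit of a bounded sequence in $X$ (\cite{OR}). This sequence is coordinatewise
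null, so we may replace it by a block sequence $(x_m)$. The sequence $(Qx_m)$ is weakly
null. By Proposition \ref{groundI} and Corollary \ref{noell1}, $(x_m)$ is weakly null in
$X$. Hence $x^{**}=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{B}}]
By Zippin's theorem (\cite{Z}), every separable reflexive space embeds into a reflexive
space with a basis. By duality, it is also a quotient of such a space. So, after
renorming, we may assume that the given space $Z$ has a normalized bimonotone basis. Let
$X$ be the space given by Theorem \ref{general} for the ground triple of Proposition
\ref{groundII}. It is a reflexive H.S.C. space. The operator $Q:X\to Z$ satisfies
$\frac12B_Z\subset Q(B_X)+\frac14B_Z$, so it is onto.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{C}}]
Let $Z$ be separable and reflexive. By Theorem \ref{B}, there is a reflexive H.S.C. space
$X$ with a basis which maps onto $Z^*$. Then $V=X^*$ is reflexive, has a basis, and
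contains an isomorphic copy of $Z$. The dual of an infinite dimensional quotient of $V$
is a subspace of $X$, and so it has the scalar-plus-compact property. Passing to
adjoints, we see that the quotient itself has this property.
\end{proof}

\begin{remark}
(a) A compact operator on an infinite dimensional real Banach space has a non-trivial
closed invariant subspace (see \cite{Si}). So, by Theorem \ref{C}, every separable
reflexive space embeds into a separable reflexive space on which every operator has such
a subspace.

(b) Theorem \ref{A}, applied to the James tree space, gives a separable H.S.C. space with
non-separable dual. Applied to $c_0$, it gives an H.S.C. space whose dual contains
$\ell^1$.
\end{remark}

We end with three questions that the method leaves open.

\begin{center}
\textbf{Problems}
\end{center}

\begin{enumerate}
\item Is every separable uniformly convex space a quotient of a uniformly convex H.S.C.
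space? The spaces constructed here contain $\ell^1_n$ uniformly.
\item Which operators factor through H.S.C. spaces? In particular, does the inclusion
$\ell^p\to\ell^q$, for $1<p<q<\infty$, factor through one?
\item Which non-separable Banach spaces are quotients of H.S.C. spaces?
\end{enumerate}

\end{document}
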